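\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\VV}{\mathbb V}\newcommand{\WW}{\mathbb W}
\newcommand{\EE}{\mathbb E}\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}\newcommand{\sU}{\mathsf U}
\DeclareMathOperator{\IH}{IH}\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Gr}{Gr}
\newcommand{\Kthree}{\mathrm{K3}}

\begin{document}
\title{Irreducible symplectic eightfolds and tenfolds\\ with second Betti number 23}
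\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that an irreducible symplectic manifold of dimension $2n=8$ or
$10$ with $b_2=23$ is a deformation $\Kthree^{[n]}$ manifold. This
identifies all $20$-dimensional moduli spaces of polarised symplectic
eightfolds and tenfolds. The main tool is a sharp inequality for the
Radon transform of a local system with finite monodromy on the
projective plane.
\end{abstract}

\section{Introduction}

An irreducible symplectic manifold is a simply-connected compact
K\"ahler manifold whose holomorphic $2$-forms are the multiples of one
symplectic form. Four kinds are known: deformations of Hilbert schemes
of $\Kthree$ surfaces, deformations of generalised Kummer varieties, and
O'Grady's examples in dimensions $6$ and $10$. Their second Betti
numbers are $23$, $7$, $8$ and $24$.

Gritsenko, Hulek and Sankaran \cite{GHS} relate the moduli spaces of
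polarised symplectic manifolds to modular varieties of orthogonal type
of dimension $b_2-3$. Their finer results concern $20$-dimensional
moduli spaces and assume that the manifolds are deformation
$\Kthree^{[n]}$ manifolds. One would like to know whether this
assumption is automatic. For fourfolds that is a question of Beauville
\cite[Question 4]{Be}.

The proof of the SYZ conjecture \cite{EM} has made such questions
accessible. Fu, Wang and Zheng showed that $b_2=23$ characterises
deformation $\Kthree^{[n]}$ manifolds in dimensions $4$ and $6$ and in
dimension at least $20$: see \cite{FWZ1}, \cite{FWZ2} and the references
there. The report \cite{JS} discusses classification by similar methods
in dimensions greater than $10$. Here we settle dimensions $8$ and $10$
(Theorem~\ref{main}). The large-dimensional arguments reconstruct a
surface from a Lagrangian fibration, and they cannot work unchanged in
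this range: the fibration of \cite{LSV} in dimension $10$ comes from a
cubic fourfold. Our result is not a complete classification. We say
nothing about $b_2\le 22$, and when $b_2=24$ we identify only the fibres
of a Lagrangian fibration.

In Section~\ref{sec:fib} we recall from \cite{FWZ1} the local system
$\WW$, with finite monodromy, that a Lagrangian fibration defines on the
Grassmannian of lines in its base.

The main new ingredient is Theorem~\ref{ineq} in
Section~\ref{sec:radon}. It compares the rank and irregularity of a
finite local system on $\PP^2$ with those of its Radon transform, and it
allows arbitrary singularities of the branch curve. In our application
it resembles the bound of Beckmann and Song \cite{BS} for $b_2$. The use
of the Hodge index theorem on a cover of the plane is in the spirit of
Kulikov \cite{Ku}.

In Section~\ref{sec:roots} we show that either the fibration comes from
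a surface or $\WW$ has rank at most $8$. The use of root systems and of
cup products in degree three is taken from \cite{FWZ1}. The additional
difficulty here is to control imprimitive monodromy groups. In
Section~\ref{sec:support} the inequality leaves only $\Kthree$ surfaces
and cubic fourfolds with at most one node. In Section~\ref{sec:torsors}
we exclude the nodal cubic and determine the deformation type.

\section{Lagrangian fibrations}\label{sec:fib}

The rest of the paper is devoted to the following theorem.

\begin{theorem}\label{main}
Let $X$ be an irreducible symplectic manifold of dimension $2n=8$ or
$10$ with $b_2(X)\ge 23$. Then one of the following holds.
\begin{itemize}
\item[\rm(i)] $X$ is a deformation $\Kthree^{[n]}$ manifold.
\item[\rm(ii)] $n=5$, $b_2(X)=24$, and a deformation of $X$ has a
Lagrangian fibration whose general fibres are the intermediate Jacobians
of the hyperplane sections of a smooth cubic fourfold.
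\end{itemize}
\end{theorem}

In particular, if $b_2=23$ then the Beauville lattice is
$3U\oplus 2E_8(-1)\oplus\langle -2(n-1)\rangle$ and the polarised moduli
spaces are those described in \cite{GHS}.

We put $t=b_2(X)-2\ge 21$. By \cite{EM}, \cite{OA}, \cite{Liu} and
\cite[Lemma 2.1]{FWZ1} we may assume, after a deformation, that $X$ is
projective of Picard number $2$ and has a Lagrangian fibration
$f\colon X\to B=\PP^n$. We may also assume that the transcendental part
$T\subset H^2(X,\QQ)$, of dimension $t$, has Hodge group
$\mathrm{SO}(T)$. The map $f$ is flat and
$R^if_*\cO_X\cong\Omega^i_B$ by \cite{Ma}.

Let $\Delta$ be the discriminant. On $B\setminus\Delta$ let $A$ be the
abelian scheme of translations of the fibres and let $\VV=R^1f_*\QQ$. We
write $j$ for the inclusion of any open set on which a local system is
defined. We use the theory of Hodge modules \cite{Sa} freely and omit
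Tate twists.

\begin{proposition}[{\cite[2.2 and 2.4--2.7]{FWZ1}}]\label{basic}
\leavevmode
\begin{itemize}
\item[\rm(i)] The period map of $\VV$ is generically finite, its
connected algebraic monodromy group is $\mathrm{Sp}_{2n}$, and $A_x$ is
simple for very general $x$.
\item[\rm(ii)] The general fibre over each component of $\Delta$ is
reduced. The local monodromy $\tau$ is either a transvection, or has
order $3$, $4$ or $6$ and $\rk(\tau-1)=2$. It does not have the
eigenvalue $-1$.
\item[\rm(iii)] $\IH^1(B,\VV)=T$, and $H^1(L,j_*\VV)=T\oplus W_L$ for a
general line $L$. The spaces $W_L$ form a local system $\WW$ with finite
monodromy group $H$. If non-zero, it is non-constant and absolutely
irreducible, and remains so on the lines of a general plane.
\end{itemize}
\end{proposition}

Let $W$ be a fibre of $\WW$, with an invariant inner product, and put
$r=\dim W$. For very general $x\in B$ let $\Sigma_x\cong\PP^{n-1}$ be the
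space of lines through $x$. Let $D_x\to\Sigma_x$ be the normal $H$-cover
that trivialises $\WW$.

\begin{proposition}[{\cite[3.2--3.5]{FWZ1}}]\label{eval}
The variety $D_x$ is irreducible. For $s$ in an $H$-stable lattice in
$W$ there are morphisms $e_s\colon D_x\to A_x$, varying algebraically
with $x$, such that
\begin{itemize}
\item[\rm(i)] $e_{s+s'}=e_s+e_{s'}$ and $e_{gs}\circ g=e_s$ for $g\in H$;
\item[\rm(ii)] if $s\ne0$ then $e_s$ is not constant, and the quotient of
$D_x$ by the stabiliser of $s$ is the normalised projective conormal
variety of $e_s(D_x)$, with its Gauss map to $\Sigma_x$.
\end{itemize}
The local system $x\mapsto\IH^3(\Sigma_x,\WW)$ is a summand of the sum of
$\VV$ and a constant local system.
\end{proposition}

These results appear in \cite{FWZ1} under a standing assumption
$n\ge6$. Their proofs need only $2n\ge8$, which is used in Lemma 2.3 and
Proposition 2.4 there.

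Let $\theta$ be the polarisation of $A$. For $s\neq0$ the class
$\sum_{g\in H}e_{gs}^*\theta$ is $H$-invariant, so it is a positive
multiple of the hyperplane class of $\Sigma_x$. Therefore
\begin{equation}\label{finite}
\text{no curve in $D_x$ is contracted by all the maps $e_s$.}
\end{equation}

\begin{lemma}\label{elliptic}
Let $\EE$ be an integral variation of weight $1$ and rank $2$ on an open
subset of a smooth projective curve $\Gamma$. If $H^1(\Gamma,j_*\EE)$ has
$h^{2,0}\le1$ then its rank is at most $20$.
\end{lemma}
\begin{proof}
If $\EE$ is constant then $g(\Gamma)\le1$ and the rank is at most $4$.
Otherwise the associated minimal elliptic surface has $q=g(\Gamma)$ and
$p_g\le1$. Thus $b_2=10+12p_g-8q\le22$, and the section and the fibre
account for two dimensions.
\end{proof}

\begin{lemma}\label{line}
A line $\ell\subset B$ is never an intersection of linear subspaces whose
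conormal bundles occur in the characteristic cycle of $\IC(\VV)$.
\end{lemma}
\begin{proof}
Covectors at $b\in B$ define commuting Hamiltonian vector fields on the
fibre $X_b$. Let $\mathfrak a_b\subset T_b^*B$ be the subspace of those
tangent to the affine part of the algebraic group that these fields
generate. A covector in the characteristic variety is killed by $df^*$
at some point of $X_b$, by the usual estimate for a proper direct image.
Its field then has a zero, so it lies in $\mathfrak a_b$.

Contraction of the fields with a K\"ahler class identifies $T_b^*B$ with
$H^1(X_b,\cO)$, which surjects onto $\Gr^0_FH^1(X_b)$. A field in
$\mathfrak a_b$ has a zero on an equivariant resolution of each
component of $X_b$, by Borel's fixed point theorem, so its class vanishes
there. Hence $\dim\Gr_1^WH^1(X_b)\le2(n-\dim\mathfrak a_b)$.

If $\ell$ is such an intersection then $\dim\mathfrak a_b\ge n-1$ along
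$\ell$. On an open subset $\ell^\circ$ the sheaf $R^1=R^1f_*\QQ|_\ell$ is
therefore an extension of a variation $\EE$ of weight $1$ and rank at
most $2$ by a variation of weight $0$. The symplectic form is non-zero on
a component of $f^{-1}(\ell)$, which has dimension $n+1$, and it vanishes
on the fibres. Since $T$ is simple it embeds in $H^1(\ell^\circ,R^1)$,
and by Hodge types it embeds in $H^1(\ell,j_*\EE)$.

On the other hand the kernel of $H^1_c(\ell^\circ,R^1)\to H^1(\ell,R^1)$
has weights at most $1$, and the cokernel of
$H^1_c(\ell^\circ,R^1)\to H^1(\ell,j_*\EE)$ has type $(1,1)$. As
$H^1(\ell,R^1)$ is a subquotient of $H^2(f^{-1}(\ell))$, we get
\[
h^{0,2}\bigl(H^1(\ell,j_*\EE)\bigr)\le h^2(f^{-1}(\ell),\cO)
=h^1(\Omega^1_B|_\ell)+h^0(\Omega_B^2|_\ell)=1.
\]
Lemma~\ref{elliptic} now gives $t\le20$, a contradiction.
\end{proof}

An irreducible subvariety of codimension $2$ in $B$ will be called a
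\emph{centre} if its conormal variety occurs in the characteristic cycle
of $\IC(\VV)$. The first part of the next corollary corresponds to
\cite[Proposition 4.4]{FWZ1}.

\begin{corollary}\label{linear}
Some component of $\Delta$ is not a hyperplane. If two distinct linear
centres lie in a hyperplane, then $n=5$ and all linear centres contain a
common plane.
\end{corollary}
\begin{proof}
If $\Delta$ were a union of hyperplanes, they would have a common point by
Lemma~\ref{line}. Then $\VV$ would be constant along the lines through
that point, contrary to Proposition~\ref{basic}(i). Two linear centres
$Z_1,Z_2$ in a hyperplane meet in a $\PP^{n-3}$, so $n=5$. Any other
linear centre meets $Z_1$ in more than a line, so it meets the plane
$Z_1\cap Z_2$ in at least a line. By the lemma it contains this plane.
\end{proof}

We also need a crude bound for $r$.

\begin{lemma}\label{slope}
We have $t+r+4n\le24(n+1)$.
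\end{lemma}
\begin{proof}
Suppose that a general line has $a_1$ points with unipotent monodromy and
$a_2$ with finite monodromy. By Euler characteristics
$t+r+4n=a_1+2a_2$. The Hodge line bundle has degree $n+1$ on the line, so
the stable height $\lambda$ of $A$ satisfies $\lambda+a_2/6\le n+1$.

The family $(A\times A^\vee)^4$ is principally polarised, has stable
height $8\lambda$, and has toric rank $8$ at the $a_1$ points. By
\cite{SB}, for any $\epsilon>0$ there is a Siegel modular form of some
weight $k$, not identically zero on this family, whose Fourier
coefficients are supported on quadratic forms of minimum at least
$\nu=k/(12+\epsilon)$. At each of the $a_1$ points it vanishes to order at
least $\min\tr(MN)$. Here $N$ is the integral positive definite monodromy
form of rank $8$, and $M$ runs over forms of rank $8$ with minimum at
least $\nu$. Hermite's constant in rank $8$ is $2$, so
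$\tr(MN)\ge8(\det M\det N)^{1/8}\ge4\nu$. Thus $4\nu a_1\le8k\lambda$, and
$a_1\le24\lambda$.
\end{proof}

\section{The Radon transform}\label{sec:radon}

We recall the properties of the Radon transform \cite{Br}. Let $M$ be a
non-constant absolutely simple pure Hodge module on $\PP^k$. The complex
on the dual space whose stalk at a hyperplane is the cohomology of $M$ on
that hyperplane is a sum of constant complexes and a shift of one
non-constant absolutely simple module $\widehat M$. The operation
$M\mapsto\widehat M$ is an involution, and it has the following
properties.
\begin{itemize}
\item[(R1)] Apart from zero sections, the characteristic cycles of $M$ and
$\widehat M$ correspond under projective duality, with multiplicities.
\item[(R2)] For a general linear subspace $\Lambda$, the variable parts of
the middle cohomology of $M$ on $\Lambda$ and of $\widehat M$ on
$\Lambda^\perp$ agree.
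\item[(R3)] $\HH^{-i}_{\rm prim}(M)\cong
\HH^{-(k-1-i)}_{\rm prim}(\widehat M)$ for $0\le i<k$.
\end{itemize}
The last of these follows from the projective bundle formula and hard
Lefschetz.

Write $\widehat{\IC(\VV)}=\IC(Y,\LL)$, where $Y\subset B^\vee$. For a
general $k$-plane $\Lambda\subset B$ with $k<n$, let $\cH_k(\Lambda)$ be the
variable part of $\IH^k(\Lambda,\VV)$ and let $h_k$ be its dimension. Thus
$\cH_0=\VV$ and $\cH_1=\WW$. On a general pencil each $\cH_k$ is zero, or
else non-constant and absolutely irreducible.

The variety $Y$ does not lie in a hyperplane, since otherwise $\VV$ would
be constant along the lines through a point. If $d=\dim Y$ then (R2)
gives
\begin{equation}\label{top}
h_k=0\ \text{ for }k\ge d,\qquad
\cH_{d-1}(\Lambda)=\Bigl(\bigoplus_{y\in Y\cap\Lambda^\perp}\LL_y\Bigr)
\Big/H^0(\LL)\ne0 .
\end{equation}
The same remarks apply to the restriction of $\VV$ to a general linear
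subspace of dimension at least $2$. Finally, suppose that $h_k\ne0$ and
let $\ell$ be the pencil of $k$-planes between general subspaces
$\Lambda_{k-1}\subset\Lambda_{k+1}$. Then (R2) and (R3) give
\begin{equation}\label{pencil}
H^1(\ell,j_*\cH_k)=\cH_{k-1}(\Lambda_{k-1})\oplus\cH_{k+1}(\Lambda_{k+1})
\oplus\IH^{k+1}_{\rm prim}(B,\VV).
\end{equation}
In particular $\cH_2$ is a variation of weight $1$. If it is non-zero then
its period map on a general pencil is not constant, because its Hodge
filtration cannot be flat.

\begin{lemma}\label{surface}
We have $r>0$. If $h_2=0$ then $Y$ is a surface.
\end{lemma}
\begin{proof}
If $r=0$, the transform of the restriction of $\VV$ to a plane is
supported on a curve of degree at least $2$. Around a simple tangent two
summands in \eqref{top} are exchanged, so a local monodromy of $\VV$ has
the eigenvalue $-1$. This is impossible.

Suppose that $h_2=0$. For a general $3$-plane $\Lambda$ the transform of
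$\VV|_\Lambda$ is then $\IC(Y',\LL')$ with $Y'$ a surface. By (R3),
$\cH_3(\Lambda)\subset H^0(\LL')$. If $h_3\ne0$ then $\LL'$ is constant of
rank $1$, and $\deg Y'\ge3$ because $\VV\ne0$. For $L\subset\Lambda$ we have
$W_L=(\QQ^{Y'\cap L^\perp}/\QQ)\otimes\cH_3(\Lambda)$. Move $\Lambda$ in a
general pencil containing $L$. No permutation of three or more letters
acts as $-1$ on the first factor, so $\cH_3$ has trivial monodromy, a
contradiction. Hence $h_3=0$. By \eqref{top} the transform of the
restriction of $\VV$ to a $4$-plane is supported on a surface. This
finishes the proof if $n=4$. If $n=5$ it gives $h_4=0$ by (R3), and we
apply \eqref{top} again.
\end{proof}

The next theorem does not involve $X$.

\begin{theorem}\label{ineq}
Let $\FF$ be a non-constant absolutely irreducible rational local system
of rank $m$, with finite monodromy, on an open subset of $\PP^2$. Suppose
that its Radon transform is $\IC(\FF')$ for a local system $\FF'$ of rank
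$m'>0$ on an open subset of the dual plane. Put $b=\dim\IH^1(\FF)$ and
$b'=\dim\IH^1(\FF')$. Then
\[
(m+b)(m'+b')\le(m+m')^2 .
\]
\end{theorem}

We first fix some notation. Let $D=\bigcup D_i$ be the branch curve, let
$g_i$ be the local monodromy along $D_i$, and put $\mu_i=\rk(g_i-1)$. For
a disc $\sU$ transverse to $D$, let $\mu(\sU)$ be the sum of the $\mu_i$
over $\sU\cap D$, and let $\rho(\sU)$ be the codimension of the invariants
of $\FF$ on $\sU\setminus D$. Then
$\dim H^1(\sU,j_*\FF)=\mu(\sU)-\rho(\sU)$. Let $\beta(\sU)$ be the rank of
the restriction $\IH^1(\FF)\to H^1(\sU,j_*\FF)$ and put
\[
\epsilon(\sU)=\mu(\sU)-\rho(\sU)-\beta(\sU)\ge0 .
\]
For a singular point $p$ of $D$, let $\sU_p$ be the intersection of a
small ball around $p$ with a general line passing close to $p$.

\begin{proof}
Put $\delta=\sum\mu_i\deg D_i$ and define $\delta'$ similarly for $\FF'$.
Euler characteristics on lines give $\delta=2m+b+m'$ and
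$\delta'=2m'+b'+m$. So the assertion is equivalent to
\begin{equation}\label{goal}
\delta+\delta'\le\delta^2/(m+b).
\end{equation}

Consider the pencil of lines through a general point $o$. The number
$\delta'$ is the sum of the ranks of $\tau-1$ for the local monodromies
$\tau$ of $H^1(\ell,j_*\FF)$ in this pencil. Each $\tau-1$ kills
$\IH^1(\FF)$ and factors through restriction to a small disc near the
point of tangency or the singular point. Hence
\begin{equation}\label{class}
\delta'\le\sum_i\mu_id_i^*+\sum_p\epsilon(\sU_p),
\end{equation}
where $d_i^*$ is the class of $D_i$, which is zero for a line.

\smallskip\noindent
1. \emph{A covering surface.} Blow up $o$. Make a base change of the
pencil, of some degree $N$, after which $D$ is a union of sections $C_k$.
Each has $C_k^2=N$. Over the singular points of $D$, repeatedly blow up
the points $y$ at which sections meet until they are disjoint there. Let
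$E_y$ be the total transform of the exceptional curve of $y$ and let
$\widetilde C_k$ be the strict transform of $C_k$. Let $S$ be an
equivariant resolution of the Galois cover of this surface that
trivialises $\FF$, and let $G$ be its group. The surface $S$ is connected.
We divide intersection numbers on $S$ by $N|G|$, so that the class $h$ of
a line has $h^2=1$.

Each $y$ lies on a section, so it is a smooth point of its fibre. Choose a
small bidisc around $y$, and let $\sU_y$ be its intersection with a nearby
fibre; this meets exactly the sections through $y$. Let $\widetilde E$ be
a connected component of the pull-back of $E_y$ to $S$, and let
$\mathcal N\supset\widetilde E$ be the corresponding component of the
inverse image of the bidisc. We claim that
\begin{equation}\label{inject}
\text{$H^1(\mathcal N,\CC)$ injects into $H^1$ of the part of $\mathcal N$ over $\sU_y$.}
\end{equation}
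Indeed, away from the special fibre a class in the kernel is a multiple of
$d\log z$, where $z$ is the coordinate on the base. It has no residues, so
it is zero.

\smallskip\noindent
2. \emph{An isotropic class.} Let $F$ be the real fibre of $\FF$, with an
invariant inner product. We consider pairs $\Phi=(\Phi_1,\Phi_2)$, where
$\Phi_1$ is a real symmetric $m\times m$ matrix of $(1,1)$-classes on $S$
and $\Phi_2$ is a Hermitian matrix of $(1,1)$-classes of size $b/2$. Put
\[
\langle\Phi,\Psi\rangle=\tr(\Phi_1\cdot\Psi_1)+2\tr(\Phi_2\cdot\Psi_2).
\]
The Hodge index theorem, applied to each real coordinate, gives
\begin{equation}\label{index}
\langle\Phi,\Phi\rangle\le\tr\bigl((\Phi_1\cdot h)^2\bigr)
+2\tr\bigl((\Phi_2\cdot h)^2\bigr).
\end{equation}

The space $\IH^{1,0}(\FF)$ consists of the equivariant $F_\CC$-valued
holomorphic $1$-forms on a resolution of the $G$-cover of $\PP^2$. Pull
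back a basis to $S$ and write it, using an orthonormal basis of $F$, as an
$m\times(b/2)$ matrix $\varphi=(\varphi_{sk})$ of $1$-forms. Define
\[
R_{ss'}=i\sum_k\varphi_{sk}\wedge\bar\varphi_{s'k},\qquad
Q_{kl}=i\sum_s\varphi_{sk}\wedge\bar\varphi_{sl},\qquad
\Omega=(R+{}^tR,\,-Q).
\]
We choose the basis so that $Q\cdot h$ is the identity. Anticommutativity
gives $\tr R^2=-\tr Q^2$. The forms $\sum_s\varphi_{sk}\wedge\varphi_{sl}$
are $G$-invariant, so they descend to $\PP^2$ and vanish. This gives
$\tr(R\cdot{}^tR)=0$. Using Schur's lemma for the second equation, we find
\[
\langle\Omega,\Omega\rangle=0,\qquad\Omega\cdot h=(b/m,\,-1).
\]

\smallskip\noindent
3. \emph{The ramification class.} Let $\Gamma$ run over the connected
components of the pull-back to $S$ of the divisor $\sum\widetilde C_k$.
The sections $\widetilde C_k$ meet only over smooth points of $D$, so each
$\Gamma$ has a well-defined inertia generator $g$. Let $P_\Gamma$ be the
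orthogonal projector onto $(g-1)F$. Then $P_\Gamma\varphi$ restricts to
zero on every irreducible component of $\Gamma$. For such a component is
fixed pointwise by $g$, or is rational, or is contracted to a smooth point
of the cover of $\PP^2$.

For $\widetilde E$ as in step 1, the monodromy group of $\sU_y$ is a normal
subgroup of the stabiliser of $\widetilde E$. Let $P_{\widetilde E}$ be the
projector onto the orthogonal complement of its invariants. It has rank
$\rho(\sU_y)$, and $P_{\widetilde E}P_\Gamma=P_\Gamma$ whenever $\Gamma$
meets $\widetilde E$. On the cover of $\sU_y$ the class of
$(1-P_{\widetilde E})\varphi$ descends to the disc, so it is zero. By
\eqref{inject} this form vanishes on the components of $\widetilde E$.

Finally let $\pi_y$ be the projector onto the image of the semipositive
matrix $Q\cdot E_y$. The kernel of this matrix corresponds to the forms
that vanish on all components over $E_y$. Hence $2\rk\pi_y\le\beta(\sU_y)$,
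again by \eqref{inject}. Put
\[
\Xi=\Bigl(\sum_\Gamma[\Gamma]P_\Gamma+\sum_{\widetilde E}[\widetilde E]P_{\widetilde E},
\ \ \sum_y[E_y]\pi_y\Bigr).
\]
Then $\Xi\cdot h=(\delta/m,0)$. By the vanishing statements above,
\[
\langle\Xi,\Omega\rangle=\sum_y\bigl(2\tr(Q\cdot E_y)-2\tr(\pi_y\,Q\cdot E_y)\bigr)=0 .
\]

We compute $\langle\Xi,\Xi\rangle$. The squares $C_k^2$ contribute $\delta$,
and the crossings over points of tangency contribute $\sum\mu_id_i^*$. A
point $y$ contributes $-\mu(\sU_y)/N$ through the strict transforms,
$2\mu(\sU_y)/N$ through the mixed terms, and
$-(\rho(\sU_y)+2\rk\pi_y)/N$ through $E_y^2$. Distinct $E_y$ are
orthogonal. Hence
\[
\langle\Xi,\Xi\rangle\ge\delta+\sum_i\mu_id_i^*+\frac1N\sum_y\epsilon(\sU_y).
\]
The line $op$ is not in the tangent cone of $D$ at $p$. So at a point over
$p$ where the base change has ramification index $e$, all the sections stay
together for at least $e$ blow-ups. There are therefore at least $N$ points
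$y$ over $p$ with $\epsilon(\sU_y)=\epsilon(\sU_p)$. By \eqref{class} we
obtain $\langle\Xi,\Xi\rangle\ge\delta+\delta'$.

\smallskip\noindent
4. Put $c=\delta/(m+b)$ and $\Phi=\Xi-c\,\Omega$. Then
$\langle\Phi,\Phi\rangle=\langle\Xi,\Xi\rangle$ and $\Phi\cdot h=(c,c)$.
So \eqref{index} gives $\delta+\delta'\le(m+b)c^2$, which is \eqref{goal}.
\end{proof}

\begin{remark}
Equality holds for the double plane branched along a smooth sextic, where
$(m,b,m',b')=(1,0,4,21)$. It also holds for a general net of cubic surfaces
in a smooth cubic fourfold, where $(m,b,m',b')=(6,2,10,22)$.
\end{remark}

\begin{corollary}\label{chain}
We have $\IH^2(B,\VV)=0$ and
\begin{equation}\label{one}
(r+h_2)(2n+t)\le(r+2n)^2 .
\end{equation}
If $h_2\neq0$ then
\begin{equation}\label{two}
(r+2n)(h_2+h_3)\le(r+h_2)^2 .
\end{equation}
If moreover $n=5$ and $\cH_3$ is non-zero with finite monodromy, then
\begin{equation}\label{three}
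(h_3+h_4)(h_2+r)\le(h_3+h_2)^2 .
\end{equation}
\end{corollary}
\begin{proof}
Apply Theorem~\ref{ineq} to $\WW$ on the lines of a general plane. Its
transform is $\VV$, with $b'=t$ and $b=h_2+\dim\IH^2(B,\VV)$. This gives
\eqref{one}. Since $r\le103$ by Lemma~\ref{slope}, it also gives
$b\le113^2/29<2^{10}$. Now $\IH^2(B,\VV)$ is a Hodge substructure of
$H^3(X)$. It is therefore stable under the Mumford--Tate algebra
$\mathfrak{so}(T)$ of $H^*(X)$, which acts on odd cohomology with
half-integral weights \cite[\S2]{GKLR}. For $t\ge21$ a non-zero
representation of this kind has dimension at least $2^{10}$. Hence
$\IH^2(B,\VV)=0$.

For \eqref{two} use $\WW$ on the lines through a point in a $3$-plane. For
\eqref{three} use $\cH_3$ on the $3$-planes between a line and a
$4$-plane. In both cases the transform is $\cH_2$, and the required lower
bounds for $b$ and $b'$ are the constant summands in \eqref{pencil}.
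\end{proof}

\section{Monodromy and root systems}\label{sec:roots}

Throughout this section we assume that $h_2\ne0$. Our aim is to show that
$r\le8$.

Let $\Pi$ be a very general plane and let $D\subset\Pi^\vee$ be the branch
curve of $\WW$. By (R1) it has two kinds of components. The \emph{curved}
components are dual to the non-linear components of $\Delta\cap\Pi$, and
there is at least one by Corollary~\ref{linear}. Around a simple tangent
two points with monodromy $\tau$ are exchanged, and the half twist acts on
the vanishing space $\operatorname{im}(\tau-1)$ as $-\tau^{\pm1}$. So the
monodromy along a curved component is a reflection, or a rotation of order
$3$, $4$ or $6$ in a plane. The other components are the lines dual to the
points of $Z\cap\Pi$, where $Z$ is a centre.

A singular point $p$ of $D$ is a general member $L_p$ of an irreducible
$(2n-4)$-dimensional family of lines in $B$. Such a family either covers
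$B$ or consists of the lines in a hyperplane. In the second case we call
$p$ \emph{special}. If a line of $D$ passes through a special point then
its centre lies in that hyperplane. Thus a line of $D$ with two special
points has a linear centre.

\begin{lemma}\label{local}
A singular point $p$ that is not special lies on at most two lines of $D$,
and $\mu(\sU_p)=\rho(\sU_p)\le r-1$.
\end{lemma}
\begin{proof}
The first claim is the trisecant lemma, applied to the section of the
centres by a general $3$-plane.

The number $\mu(\sU_p)-\rho(\sU_p)$ is the multiplicity of $T_p^*$ in the
characteristic cycle of $\IC(\WW)$, plus the dimension of its upper stalk
cohomology at $p$. The first term is zero by (R1), since
$L_p\not\subset\Delta$. The second is at most the dimension of the
coinvariants of $\VV$ on $L_p$. The line $L_p$ passes through a very
general point $x$, where $A_x$ is simple. If there were coinvariants then
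$\VV$ would be constant on $L_p$, contrary to Proposition~\ref{basic}(i).

The lines of the family through $x$ form a variety of dimension at least
$n-3\ge1$. So $D_x$ contains a curve fixed pointwise by the local
monodromy group $H_p$. On this curve $e_{gs}=e_s$ for $g\in H_p$. If
$W^{H_p}=0$ then every $e_s$ contracts the curve, contrary to
\eqref{finite}.
\end{proof}

The next lemma is a form of the cup product argument of \cite{FWZ1}.

\begin{lemma}\label{cup}
There is no spanning set $s_1,\dots,s_k$ of non-zero lattice vectors of $W$,
permuted up to sign by $H$, such that for every $\kappa\in H^3(A_x)$ the
assignment $s_i\mapsto e_{s_i}^*\kappa\in\IH^3(D_x)$ extends linearly to $W$.
\end{lemma}
\begin{proof}
The linear extension is $H$-equivariant, so we obtain a map of local
systems $\bigwedge^3\VV\to\IH^3(\Sigma_x,\WW)$. By Propositions
\ref{basic}(i) and \ref{eval} it kills the primitive part. In particular
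$e=e_{s_1}$ pulls back all holomorphic $3$-forms to zero, and
$\dim e(D_x)\le2$.

Let $h$ be the hyperplane class on $D_x$ and put $\eta=e^*\theta$. The map
$a\mapsto(s\mapsto h\,e_s^*a)$ from $\VV$ to $\IH^3(\Sigma_x,\WW)$ is
non-zero by hard Lefschetz, and $\VV$ has multiplicity at most $1$ in the
target. So there is a constant $c$ with $\eta\,e^*a=c\,h\,e^*a$ for all
$a\in H^1(A_x)$. It follows that $\eta^2=c\,h\eta$. Since
$\dim D_x=n-1\ge3$, we have $0=\eta^3h^{n-4}=c^2\eta h^{n-2}$, so $c=0$.
Hence $\eta^2h^{n-3}=0$ and $C=e(D_x)$ is a curve.

By Proposition~\ref{eval}(ii), the inverse image of a general line
$\ell\subset\Sigma_x$ in the quotient of $D_x$ by the stabiliser of $s_1$ is
birational to $C$. So $H^1(\ell,j_*\WW)$ is a summand of a Hodge structure
independent of $\ell$. By \eqref{pencil} the period map of $\cH_2$ is
constant on the planes through $x$, a contradiction.
\end{proof}

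\begin{lemma}\label{primitive}
There is no decomposition $W=W_1\oplus\dots\oplus W_k$ with $k\ge2$ whose
non-zero summands are permuted by $H$.
\end{lemma}
\begin{proof}
The summands would be permuted transitively. Lemma~\ref{cup} excludes
summands of dimension $1$. After merging summands we may assume that the
permutation group $G$ is primitive. An element $g$ that moves a summand has
$\rk(g-1)\ge2$, with equality only for an involution. So the curved
components act trivially on the set of summands, and $G$ is a quotient of
the fundamental group of the complement of some lines of $D$. We call a line
\emph{moving} if its meridian is non-trivial in $G$. An element that fixes no
summand has $\rk(g-1)\ge r/2$. By Lemma~\ref{local}, two lines with such
meridians can meet only at a special point.

\smallskip\noindent
1. Suppose that there is a moving line $\ell_0$ with a point $p\in\ell_0$ such
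that $\ell_0$ meets the other moving lines only at $p$ or at non-special
points. We claim that all moving lines pass through $p$.

Otherwise those that do not pass through $p$ generate a non-trivial normal
subgroup $G'$. This is the monodromy group of a general line through $p$,
which we may take close to $\ell_0$. Along $\ell_0\setminus\{p\}$ the
arrangement has only double points, so the meridian of $\ell_0$ centralises
$G'$. As $G$ is primitive, both $G'$ and its centraliser are transitive, so
both act freely. This is impossible at the point where $\ell_0$ meets a
moving line not through $p$.

Moreover $p$ is special. For otherwise there would be exactly two moving
lines, and each meridian would generate $G$.

If no such $\ell_0$ exists then every moving line has two special crossings,
and Corollary~\ref{linear} applies. So we are in one of two cases:
\begin{itemize}
\item[(a)] the centres of the moving lines lie in a hyperplane $B_1$;
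\item[(b)] $n=5$, and these centres are linear and contain a plane $B_2$.
\end{itemize}

\noindent
2. In case (a) put $P=\Pi^\vee$ and $p=[\Pi\cap B_1]$. In case (b) take a
general $3$-plane $\Lambda$ and a very general point $x\in\Lambda$. Let $P$ be
the plane of lines through $x$ in $\Lambda$, and let $p$ be the line joining
$x$ to $\Lambda\cap B_2$. By Corollary~\ref{chain} and \eqref{pencil}, the
space $I=\IH^1(P,\WW)$ is $\cH_2(\Pi)$ in case (a) and $\VV_x$ in case (b).
In both cases the permutation monodromy on $P$ is branched only along lines
through $p$. So for a general line $\ell\subset P$ through $p$,
\[
H^1(\ell,j_*\WW)=\textstyle\bigoplus_{i=1}^kH^1(\ell,j_*\WW_i).
\]

The restriction of $I$ to this space is injective. In case (b) this follows
from \eqref{finite} and the simplicity of $A_x$. In case (a), a closed
$\WW$-valued $1$-form vanishing on the lines through $p$ would give
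invariants of $\WW$ on $\ell$. By irreducibility $\WW$ would then be constant
on $\ell$. But $\ell$ meets a curved component away from $p$.

As $\ell$ moves in the pencil, the $k$ summands are permuted transitively
and $I$ is constant. So $I$ injects into each summand. On the other hand
$H^1(\ell,j_*\WW)$ is a subquotient of the degree one cohomology of
$\IC(\WW)$ on $\ell$, which is the sum of $I$ and the stalk at $[\ell]$ of the
Radon transform. Since $k\ge2$, the simple factors of the Hodge structure $I$
occur in that stalk.

In case (a) this is the stalk of $\IC(\VV)$ at a general point $b\in B_1$. So
the period map of $\cH_2$ is constant on the planes through $b$, and these
include general pencils. In case (b) it is the stalk of the transform of
$\VV|_\Lambda$ at a general plane through $\Lambda\cap B_2$. So the period map
of $\VV$ is constant as $x$ moves in that plane. Both conclusions are false.
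\end{proof}

\begin{proposition}\label{eight}
If $h_2\ne0$ then $r\le8$.
\end{proposition}
\begin{proof}
Let $I\subset W$ be an $H$-stable lattice. We first show that some reflection
preserves $I$. This is clear unless the monodromy $g$ along a curved
component is a rotation. In that case identify its plane with $\CC$, so that
$g$ acts by a root of unity $\zeta$ and $(g-1)I=\ZZ[\zeta]$. The projection of
$I$ to this plane lies in $(\zeta-1)^{-1}\ZZ[\zeta]$, on which
$2\operatorname{Re}$ is integral. So the reflection in the vector $1$
preserves $I$.

The reflections of $I$ therefore define a non-empty $H$-stable root system.
It spans $W$, and it is irreducible by Lemma~\ref{primitive}. Suppose that
$r\ge9$. The same lemma excludes the types $B_r$, $C_r$ and $D_r$. So the type
is $A_r$ and $H\subset S_{r+1}\times\{\pm1\}$. Let $\chi$ be the projection of
$H$ to $\{\pm1\}$, and let $s_0,\dots,s_r$ be lattice vectors with sum zero
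that are permuted by $S_{r+1}$. For $\kappa\in H^3(A_x)$ the class
$\sum e_{s_i}^*\kappa$ lies in $\IH^3(\Sigma_x,\chi)$. We show that it is zero,
which contradicts Lemma~\ref{cup}. This is clear if $\chi$ is trivial.

An element $g=-w$ with $w\in S_{r+1}$ has $\rk(g-1)\ge(r-1)/2$, with equality
only if $w$ is an involution without fixed points. So a non-trivial $\chi$ is
branched only along lines of $D$, and along at least two of them. Suppose
that two of them meet at a non-special point $p$. By Lemma~\ref{local} no
other branch passes through $p$, and their meridians $-w$, $-w'$ are
commuting involutions. The group $\langle w,w'\rangle$ is not transitive on
$r+1$ letters, so $w$ and $w'$ have a common non-zero fixed vector in $W$.
Then $\rho(\sU_p)<\mu(\sU_p)$, contrary to the same lemma.

So these lines meet only at special points. Either their centres lie in one
hyperplane, or they are all linear and contain a common plane. In both cases
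the isomorphism class of $(\Sigma_x,\chi)$ is constant as $x$ moves along the
lines through a suitable point. By Proposition~\ref{basic}(i), no non-zero
quotient of $\bigwedge^3\VV$ has constant periods along these lines. Hence
the map $\bigwedge^3\VV\to\IH^3(\Sigma_x,\chi)$ is zero.
\end{proof}

\section{Cubic fourfolds and $\Kthree$ surfaces}\label{sec:support}

We can now determine $\VV$.

\begin{proposition}\label{cubic}
If $h_2\ne0$ then $n=5$, $Y$ is a cubic fourfold and $\VV$ is the third
cohomology of its hyperplane sections. Either $Y$ is smooth and $t=22$, or
its only singularity is one node and $t=21$.
\end{proposition}
\begin{proof}
We know that $1\le r\le8$ and that $h_2$ is even. If $n=4$ then \eqref{one}
gives $29(r+2)\le(r+8)^2$, which is false. If $n=5$ and $h_2\ge4$ it gives
$31(r+4)\le(r+10)^2$, which is also false. So $n=5$ and $h_2=2$.

If $h_3=0$, the transform of the restriction of $\VV$ to a $4$-plane would be
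a variation of weight $1$ on a threefold. By \eqref{top} and $h_2=2$ this
threefold would be a hyperplane, which is impossible. So $h_3\ge1$.

Let $P$ be the plane of lines used for \eqref{two}. By (R3) and
\eqref{pencil}, $\cH_3$ is a summand of $\IH^2(P,\WW)$. Suppose that $\psi$ is
a non-zero $(2,0)$-form in this group, and let $u_0=0$ be a general line of
$P$. The residues of the forms $\psi u/u_0$, for linear forms $u$, span a
$2$-dimensional space of holomorphic forms in the variable cohomology of
that line. But this cohomology is $\cH_2$, which has $h^{1,0}=1$. Hence
$\cH_3$ has a single Hodge type, and its monodromy is finite.

Now \eqref{two} gives $r\ge5$ and $h_3\le3$. It also gives $r\ge6$ if $h_3=2$,
and $r=8$ if $h_3=3$. Then \eqref{three} gives $h_4=0$, and either $h_3=1$ or
$(r,h_3)=(6,2)$. By \eqref{top}, $Y$ is a hypersurface. It is a quadric with
$\LL$ constant, or a quadric with $\LL$ of rank $1$ and order $2$, or a cubic
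with $\LL$ constant.

In the first case $h_2=0$. In the second case $r=6$, and $W$ is the
anti-invariant part of $\IH^2$ of a double cover of a normal quadric surface.
The branch curve has degree $4$ because $h_2=2$. So the cover is the product
of $\PP^1$ and an elliptic curve, or a normal intersection of two quadrics in
$\PP^4$. This gives $r\le5$, a contradiction. So $Y$ is a cubic and $r=6$.

Consider a cubic $k$-fold with isolated singularities, of Milnor numbers
$\mu_y$ and sectional Milnor numbers $\mu_y'$. Its class is
$3\cdot2^k-\sum(\mu_y+\mu_y')$ by \cite{Te}. So in a general pencil of
hyperplane sections
\[
\sum\rk(\tau-1)\le3\cdot2^k-\sum\mu_y .
\]
The general plane section of $Y$ is smooth, since $h_2=2$. For the general
sections of dimension $k=2,3,4$ the left-hand side is at least $12$, $24$ and
$t+26$ respectively, by \eqref{pencil} and Proposition~\ref{basic}(iii).
Successively we find that the surface sections are smooth, that the threefold
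sections are smooth, and that $t\le22-\sum\mu_y$ on $Y$. If $Y$ is smooth then
$t=22$ by (R3).
\end{proof}

The next proposition is the analogue for $n=4,5$ of the reconstruction of a
$\Kthree$ surface in \cite{FWZ1}.

\begin{proposition}\label{k3}
If $h_2=0$ then $t=21$, and there is a $\Kthree$ surface $S$ with
$\Pic S=\ZZ H_S$ such that $B$ is a complete linear system on $S$ and $\VV$ is
the first cohomology of its curves. Either $B=|H_S|$, or $n=5$, $H_S^2=2$ and
$B=|2H_S|$.
\end{proposition}
\begin{proof}
By Lemma~\ref{surface}, $Y$ is a surface, of degree at least $n-1$. The
monodromy of $\LL$ is finite by \eqref{top}. By (R3) and
Corollary~\ref{chain} we have $\IH^2_{\rm prim}(Y,\LL)=T$ and
$\IH^1(Y,\LL)=0$.

\smallskip\noindent
1. \emph{$\LL$ has rank $1$.} If $Y^\vee$ is a hypersurface, the monodromy of
$\VV$ along it is unipotent and $\rk(\tau-1)=\rk\LL$ by (R1). So $\rk\LL=1$.
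Otherwise $Y$ is a tangent surface or a cone.

Suppose that $Y$ is the tangent surface of a curve $\Gamma$. The conormal
variety of its cuspidal edge has multiplicity at least $2\rk\LL-i$, where $i$
is the dimension of the local invariants of $\LL$ there. By (R1) this is at
most $2$. If $\rk\LL\ge2$ then $\LL$ is therefore unramified along $\Gamma$. A
general hyperplane tangent to $\Gamma$ cuts the normalisation of $Y$ in a
nodal curve. So the monodromy along $\Gamma^\vee$ is unipotent with
$\rk(\tau-1)=2$, which is impossible.

Suppose that $Y$ is a cone, and let $\EE$ be the variation $H^1(\ell,j_*\LL)$ on
the curve $\Gamma$ of rulings $\ell$. A general hyperplane through the vertex
contains $\deg Y$ rulings. Their cohomology is a subquotient of a stalk of
$j_*\VV$, so $\deg Y\cdot\rk\EE\le2n$ and $\rk\EE\le2$. But
$H^1(\Gamma,j_*\EE)$ contains $T$ and has $h^{2,0}=1$. This contradicts
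Lemma~\ref{elliptic}.

\smallskip\noindent
2. \emph{Suppose that $\LL$ is constant.} A resolution $S'$ of $Y$ has $p_g=1$.
Its minimal model $S$ has $t+1\le b_2=22-8q-K_S^2$. So $t=21$, $q=K_S^2=0$ and
the Picard number is $1$. Thus $S$ is a $\Kthree$ surface. A general
hyperplane section $C\subset S'$ has genus $n$, and
$\cO_C(1)=K_C-K_{S'}|_C$ has $n$ sections. Since $|K_C|$ has no base points,
$K_{S'}\cdot C=0$. So the linear system on $S$ is free and complete. If it is
$|kH_S|$ then $k^2H_S^2=2n-2$. The only solution with $k>1$ is $k=H_S^2=2$, and
that system is not birational. So $k=1$.

\smallskip\noindent
3. \emph{Suppose that $\LL$ has order $2$.} Let $S'$ be a resolution of the
double cover of $Y$, with involution $\iota$. Up to scalars it has exactly one
anti-invariant holomorphic $2$-form $\sigma$. Let $\widetilde C\to C$ be the
induced double cover of the normalisation of a general hyperplane section,
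defined by a line bundle $\eta$. Then
\[
n=h^0(K_C+\eta)=g(C)-1+\deg\eta .
\]
The residues of $\sigma u/u_0$, where $u$ is linear and $u_0$ defines the
hyperplane, give $n$ independent sections of $K_C+\eta$. So
$|K_C+\eta|=|\cO_C(1)|+F$ with fixed part $F$, and
$K_{S'}\cdot\widetilde C=2\deg F$.

Riemann--Roch gives $h^0(F-\eta)=\deg F$. If $\deg F\ge2$ then, by Clifford's
theorem and $n\ge4$, the class $F-\eta$ is a $g^1_2$. In that case
$\cO_C(1)=K_C-g^1_2$ is not birational. Hence $\deg F\le1$. Since
$\widetilde C^2\ge6$, the Hodge index theorem shows that the minimal model $S$
has $K_S^2=0$.

If $S$ had Kodaira dimension $1$ then $\iota$ would preserve its elliptic
fibration. The space $T$ would lie in the anti-invariant cohomology of a
variation of rank $2$ on the quotient of the base, contrary to
Lemma~\ref{elliptic}. So $S$ is a $\Kthree$ surface of Picard number $1$, and
$\iota$ makes it a double plane branched along a smooth sextic.

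The curves $\widetilde C$ come from plane curves of some degree $k$. The
multiplicities of their base points on $S$ add up to $2\deg F\le2$, so $\iota$
has at least $6k-2$ fixed points on $\widetilde C$. Thus $\deg\eta\ge2$, which
forces $F=0$. Then $C$ is a smooth plane curve and $n=k(k+3)/2$. So $n=5$ and
$k=2$.
\end{proof}

\section{Torsors and deformation type}\label{sec:torsors}

It remains to pass from $\VV$ to $X$. In each case of Propositions
\ref{cubic} and \ref{k3}, let $(V_\ZZ,\theta)$ be the unimodular middle
cohomology lattice of the curves or cubic threefolds. The discriminant has an
irreducible component $\Delta_1$ with monodromy
$\tau_v=1+\theta(\cdot,v)v$, where the vanishing cycles $v$ are conjugate up
to sign. In two cases there is a second component $\Delta_2$, with monodromy
$\tau_u^2$ and $u$ primitive. For the nodal cubic, $\Delta_2$ consists of the
hyperplanes through the node. For $|2H_S|$ it consists of the line pairs.

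\begin{lemma}\label{lattice}
Every monodromy-invariant lattice in $V_\ZZ\otimes\QQ$ is a multiple of
$V_\ZZ$. So $A$ is the family of Jacobians or intermediate Jacobians.
\end{lemma}
\begin{proof}
Let $V_1$ be the span of the conjugates of $v$. It is enough to show that
$V_1=V_\ZZ$. For then an invariant subspace of $V_\ZZ/p$ either contains all
the $v$ or is orthogonal to them all, so $V_\ZZ/p$ is irreducible for every
prime $p$. By Lefschetz theory, applied to a smoothing in the case of the
nodal cubic, the conjugates of $u$ and $v$ generate $V_\ZZ$. So we must show
that $u\in V_1$.

For the nodal cubic a general line meets $\Delta_2$ once. The $\tau_v$ act
trivially on $V_1^\vee/V_1$, hence so does $\tau_u^2$. If $\nu u$ is primitive
in $V_1$ this says that $\nu^2$ divides $2$. So $\nu=1$.

For $|2H_S|$, fix one line of a pair and move the other in the pencil through
the vertex. The complement in $S$ of the curve over the fixed line has
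$H_1=0$. So the vanishing cycles of this pencil generate the homology of the
moving curve with the two base points removed. They are conjugates of $v$, and
$u$ is a loop around a base point.
\end{proof}

Since $K_X$ is trivial and the fibres are reduced in codimension $1$, the
components of a general singular fibre form a torsor under the component group
of the N\'eron model of $A$ \cite[Chapter 4]{BLR}. Over $\Delta_2$ this group is
$\ZZ/2$, so the components define a double cover of $\Delta_2$. This cover is
irreducible, because $X$ has Picard number $2$.

\begin{lemma}\label{cover}
The nodal cubic does not occur. For $|2H_S|$ the double cover of $\Delta_2$ is
the one given by ordering the two lines.
\end{lemma}
\begin{proof}
The smooth locus of $\Delta_2$ is $\PP^4$ in the first case and has fundamental
group $\ZZ/2$ in the second. So it suffices to show that the cover is
unramified at the general point $z$ of any divisor in $\Delta_2$.

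First we describe the points $z$ that lie on $\Delta_1$. For $|2H_S|$, either
one of the lines is simply tangent to the sextic or the vertex lies on the
sextic. For the nodal cubic, the lines through the node form a smooth
intersection of a smooth quadric and a cubic in $\PP^4$. The hyperplane $z$ is
tangent either to this surface or to the quadric, and the cubic threefold
accordingly has two nodes or one $A_2$ point. In all four cases a transverse
disc near $z$ meets each of $\Delta_1$ and $\Delta_2$ once, and the two vanishing
cycles $u$, $v$ are linearly independent. For two nodes this holds because they
impose independent conditions on linear forms. For a tangent line it is clear,
and in the other two cases $\theta(u,v)=\pm1$.

Over $B\setminus\Delta$ the torsor $X$ has finite order, so it is defined by a
cocycle $c$ with values in $V_\ZZ\otimes\QQ/\ZZ$. Let $K$ be the strictly
henselian field at a component of $\Delta$. Then $X(K)\ne\emptyset$ and
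$A(K)\otimes\QQ/\ZZ=0$, so $c$ is a coboundary on each meridian. By the
independence of $u$ and $v$, the map
$a\mapsto(\theta(a,v),2\theta(a,u))$ onto $(\QQ/\ZZ)^2$ is surjective. So $c$ is a
coboundary on the local fundamental group at $z$. This is also true, trivially,
if $z\notin\Delta_1$. The multisection defined by $c$ therefore has a
single-valued branch near $z$. This branch selects one component of the fibres
over $\Delta_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $h_2\ne0$ then Proposition~\ref{cubic} and Lemmas \ref{lattice} and
\ref{cover} give (ii). Otherwise let $S$ be as in Proposition~\ref{k3} and let
$\pi\colon\cC\to B$ be the universal curve. As in \cite{FWZ1}, we compare $X$
with a moduli space of twisted sheaves.

Let $B_0\subset B$ be a sufficiently small open set whose complement has
codimension at least $2$, and put $\cC_0=\pi^{-1}(B_0)$. The generic fibre of $f$
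extends to a torsor of finite order under the N\'eron model over $B_0$. In the
case $|2H_S|$ we subtract the torsor $\Pic^1$. Its components over $\Delta_2$ have
bidegrees $(1,0)$ and $(0,1)$, so by Lemma~\ref{cover} the difference has trivial
cover of components. In either case we obtain a torsion class that comes from the
identity component of the N\'eron model. It therefore lifts to
$H^1(B_0,R^1\pi_*\mu_N)$ for some $N$.

The obstruction to lifting it to $H^2(\cC_0,\mu_N)$ lies in the kernel of
$H^3(B_0,\mu_N)\to H^3(\cC_0,\mu_N)$. This kernel is zero. Indeed, a class in
$H^3(B_0,\mu_N)$ is determined by its residues in codimension $2$, and over points
of codimension $2$ the curves are reduced, so the residues are visible on $\cC$.
By purity $H^2(\cC_0,\mu_N)=H^2(\cC,\mu_N)$, and $\cC$ is a projective bundle over
$S$. So the lift may be taken to be a class $\alpha\in H^2(S,\mu_N)$.

The generic fibre of $f$ is thus a component of the scheme of $\alpha$-twisted
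line bundles on the generic curve. Hence $X$ is birational to the moduli space of
stable $\alpha$-twisted sheaves on $S$ with a Mukai vector
$\mathbf v=(0,kH_S,\chi)$, where $k=1$ or $2$.

The vector $\mathbf v$ is primitive. This is clear if $k=1$. If $k=2$ and
$\mathbf v$ were divisible by $2$, then over a line pair there would be twisted
line bundles in this torsor with equal degrees on the two components. They would
give a monodromy-invariant component over $\Delta_2$, contrary to the
irreducibility of the double cover.

So the moduli space is a deformation $\Kthree^{[n]}$ manifold (\cite{Yo},
\cite{BM}; see also \cite{HM}). Birational projective symplectic manifolds are
deformation equivalent \cite[Theorem 4.6]{Hu}, and (i) follows.
\end{proof}

\end{document}
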